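\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\title[Prescribed Continuous Mean Curvature]{Closed Hypersurfaces with Prescribed Continuous Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every continuous function on a closed oriented Riemannian manifold of dimension between $3$ and $7$ is the mean curvature of a closed almost embedded hypersurface. The metric only needs to be $C^1$. The main step is a compactness theorem for min-max hypersurfaces which uses no derivative of the prescribing function. As an application, we obtain closed minimal hypersurfaces for all $C^1$ metrics in these dimensions.
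\end{abstract}

\maketitle

\section{Introduction}

Let $M^{n+1}$ be a closed, connected, oriented smooth manifold with a Riemannian metric $g$, and let $h$ be a function on $M$. A two-sided immersion $\iota:\Sigma^n\to M$ with unit normal $\nu$ has prescribed mean curvature (PMC) $h$ if $H=\dv_\Sigma\nu$ equals $h\circ\iota$. This is the Euler--Lagrange equation of the energy
\[E(\Omega)=P(\Omega)-\int_\Omega h,\]
where $P$ denotes perimeter. The equation involves only the values of $h$ and the first derivatives of $g$. So it makes sense as soon as $h$ is continuous and $g$ is $C^1$. We show that it has a closed solution in this generality.

\begin{theorem}\label{T:main}
Suppose $3\le n+1\le7$, $g$ is $C^1$, and $h$ is continuous. Then there is a nonempty, closed, two-sided, almost embedded hypersurface $\iota:\Sigma\to M$ with the following properties.
\begin{enumerate}
\item Its sheets are graphs of class $W^{2,q}$ for every $q<\infty$, and $H=h$ almost everywhere on $\Sigma$. If $g\in C^{1,\alpha}$ and $h\in C^{0,\alpha}$ with $0<\alpha<1$, the sheets are $C^{2,\alpha}$.
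\item At most two sheets pass through any point. Two sheets through the same point have opposite normals there.
\item There is a set $\Omega$ of finite perimeter with $\partial\Omega=\iota_\#\Sigma$ as currents, and $\Area(\Sigma)-\int_\Omega h=W$. If $\HH^n(\{h=0\})=0$, then $\iota$ is injective outside a null set.
\end{enumerate}
\end{theorem}

An immersion is {\bf almost embedded} if every point of its image lies in a coordinate cylinder in which the immersion consists of finitely many ordered graphs $u_1\le\dots\le u_m$, called sheets. A {\bf path} is an $L^1$-continuous one-parameter family of sets of finite perimeter. The {\bf width} is
\[W=\inf_\gamma\sup_tE(\gamma(t)),\]
where $\gamma$ runs over all paths from $\emptyset$ to $M$.

The case $h=0$ extends the existence theorem for minimal hypersurfaces to metrics whose curvature is not defined pointwise.

\begin{theorem}\label{T:minimal}
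Every closed oriented manifold of dimension $3\le n+1\le7$ with a $C^1$ Riemannian metric contains a closed almost embedded minimal hypersurface, of class $W^{2,q}$ for every $q<\infty$.
\end{theorem}

\subsection{The Existence Problem}
The problem of finding closed PMC surfaces was raised by Yau \cite[Problem 59]{Y}. For smooth metrics on closed manifolds, the case $h=0$ is the theorem of Almgren, Pitts \cite{P} and Schoen--Simon \cite{SS}. In dimensions $3$ to $7$, Zhou--Zhu solved the problem for constant $h$ in \cite{ZZ1}, and for an open dense set of smooth $h$ in \cite{ZZ2}. Bellettini--Wickramasekera \cite{BW} solved it for nonnegative Lipschitz $h$ in all dimensions, allowing a small singular set. General smooth $h$ is treated by approximation in \cite[Section 2]{CDLZZ}. As far as we know, the existence of a closed almost embedded solution was open for H\"older continuous $h$, even when $h$ is positive and $g$ is smooth.

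The compactness theorems behind these results come from the second variation
\begin{equation}\label{E:second}
\int_\Sigma|\nabla\varphi|^2-\big(|A|^2+\Ric(\nu,\nu)+\partial_\nu h\big)\varphi^2.
\end{equation}
If we approximate $h$ uniformly, or $g$ in $C^1$, we lose control of the last two terms of the potential. This loss is not a technical one. Any embedded PMC hypersurface becomes strictly stable after an arbitrarily small uniform change of $h$, so a bound on the Morse index gives no compactness. See Section \ref{S:examples}.

\subsection{Passes}
We replace the index bound by a property which involves only values of the energy. We call $\Omega$ a {\bf pass} if there is no increasing path $\gamma:[0,1]\to\{\text{sets of finite perimeter}\}$ with
\[\gamma(0)\subset\Omega\subset\gamma(1),\qquad E(\gamma(t))<E(\Omega)\ \text{ for all }t.\]

The proof has two parts. First we show that for generic smooth data, one of the min-max solutions of Zhou--Zhu is a pass. Then we prove compactness of passes. A region of radius $r$ where the hypersurface bends a definite amount can be pushed either inward or outward. This saves area of order $r^n$, while $h$ contributes only $O(r^{n+1})$. Two such regions would give a path forbidden by the definition. When the second region is much smaller than the first, we examine it at the scale of the first, where it still fails to minimize area.

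Increasing sweepouts were introduced into min-max theory by Chambers--Liokumovich \cite{CL}. The device of combining a deformation to one side in one region with a deformation to the other side in another region was used by Chodosh--Liokumovich--Spolaor \cite{CLS} to study singularities of minimal hypersurfaces. Bellettini--Workman \cite{BWo} use a related path. Here the device gives an estimate which is uniform in the data. The remaining steps are convergence away from a concentration set, removal of the singularity, and a count of the sheets. This is the scheme of Choi--Schoen \cite{CS}, which Sun \cite{Su} carried out for self-touching limits of constant mean curvature surfaces of bounded area and genus.

\subsection{Organization of the Paper}
Section \ref{S:minmax} constructs passes for smooth data. Section \ref{S:estimate} proves the regularity estimate for passes. Section \ref{S:compact} contains the compactness theorem and the proof of Theorem \ref{T:main}. Section \ref{S:examples} gives examples. We assume $2\le n\le6$ throughout, and we identify sets which differ by a null set.

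\section{Min-max for Smooth Data}\label{S:minmax}
In this section $g$ and $h$ are smooth. We write $|X|$ for volume. The energy is lower semicontinuous in $L^1$, its sublevel sets are compact, and
\begin{equation}\label{E:sub}
E(X\cap Y)+E(X\cup Y)\le E(X)+E(Y).
\end{equation}
We refer to \cite{M} for these and other standard facts on perimeter.

We call $\Omega$ an {\bf $h$-domain} if $\partial\Omega=\iota_\#\Sigma$ for a nonempty smooth closed almost embedded hypersurface, where $\iota$ is injective outside a null set and $H=h$ with respect to the outer normal.

\subsection{Tools for Min-max}
A path is $\mathbf F$-continuous if its boundaries also vary continuously as varifolds. By Reshetnyak's theorem, this holds when the perimeter is continuous along the path.

Fix an $\mathbf F$-continuous path $\Phi_0$ from $\emptyset$ to $M$. Let $\Pi$ be the set of sequences $\{\Phi_i\}$ of $\mathbf F$-continuous paths which are homotopic to $\Phi_0$ in $L^1$, by homotopies whose endpoints stay within $\mathbf F$-distance $o(1)$ of $\emptyset$ and $M$. Put
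\[\mathbf L=\inf_{\{\Phi_i\}\in\Pi}\ \limsup_{i\to\infty}\ \max_tE(\Phi_i(t)).\]
We use the theorem of Zhou--Zhu in the following form.

\begin{theorem}[{\cite[Proposition 0.2]{ZZ2}, \cite[Theorem 1.7]{Z}}]\label{T:ZZ}
There is an open dense set $\mathcal S(g)\subset C^\infty(M)$ with the following property. Suppose $h\in\mathcal S(g)$, $\int_Mh\ge0$ and $\mathbf L>\max\{E(\emptyset),E(M)\}$. If $\{\Phi_i\}\in\Pi$ attains $\mathbf L$, then a sequence of slices $\Phi_{i_j}(t_j)$, with $i_j\to\infty$, converges in $L^1$ to an $h$-domain of energy $\mathbf L$.
\end{theorem}

Our paths will only be $L^1$-continuous, so we need an interpolation lemma. Such lemmas go back to Pitts \cite{P}. We include a direct proof.

\begin{lemma}\label{L:interp}
For every path $\gamma$ and every $\eta>0$ there is an $\mathbf F$-continuous path $\Phi$ with the same endpoints such that, for all $t$,
\[|\Phi(t)\triangle\gamma(t)|\le\eta,\qquad E(\Phi(t))\le\sup E\circ\gamma+\eta.\]
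\end{lemma}

\begin{proof}
First let $Z,Z'$ agree outside a geodesic ball of small radius $2r$. Distinct small geodesic spheres meet in an $\HH^n$-null set, so only countably many of them carry perimeter of $Z$ or $Z'$. Hence we can find $p$ such that $Z=Z'$ outside $B_{3r}(p)$ and no sphere $\partial B_t(p)$ with $t\le 3r$ carries such perimeter. Then
\[P(Z\setminus B_t)=P(Z;M\setminus\overline{B_t})+\HH^n(Z\cap\partial B_t),\]
where $Z$ is represented by its points of density one. Both terms are continuous in $t$. For the second, apply the divergence theorem to $\nabla\dist(p,\cdot)$ on $Z\cap(B_t\setminus B_s)$. Follow $Z\setminus B_t$ for $0\le t\le3r$, and then follow $Z'\setminus B_t$ backwards. This joins $Z$ to $Z'$ by an $\mathbf F$-continuous path which changes nothing outside $B_{3r}(p)$ and has perimeter at most $\max\{P(Z),P(Z')\}+Cr^n$.

Now let $X,Y$ satisfy $|X\triangle Y|\le\delta$. Cover $M$ by $m=m(r)$ balls of radius $r$. By the coarea formula, we can enlarge them to balls $B^j$ of radius less than $2r$ whose boundaries carry no perimeter of $X$ or $Y$, with $\HH^n(\partial B^j\cap(X\triangle Y))\le2\delta/r$. Set
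\[C_j=B^j\setminus\bigcup_{i<j}B^i,\qquad d_j=P(Y;C_j)-P(X;C_j).\]
Replace $X$ by $Y$ in one cell $C_j$ at a time, in increasing order of $d_j$. In this order every partial sum of the $d_j$ is at most $\max\{0,P(Y)-P(X)\}$. Perform each replacement as in the first paragraph. Along the resulting path the perimeter is at most
\[\max\{P(X),P(Y)\}+2m\delta/r+Cr^n,\]
and the $L^1$-distance to $X$ is at most $\delta+Cr^{n+1}$. Choose $r$ and then $\delta$ small, and apply this between consecutive points of a fine partition of $\gamma$.
\end{proof}

The next lemma produces increasing paths. Its proof is the uncrossing argument of Bienstock--Seymour \cite{BS}; compare \cite{CL}.

\begin{lemma}\label{L:nested}
Suppose that for every $\delta>0$ there are sets $\emptyset=X_0,\dots,X_N=M$ with
\begin{equation}\label{E:chain}
|X_i\setminus X_{i-1}|\le\delta,\qquad E(X_i)\le w+\delta.
\end{equation}
Then there is an increasing path $\Omega_v$, $0\le v\le|M|$, with $|\Omega_v|=v$ and $E(\Omega_v)\le w$.
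\end{lemma}

\begin{proof}
Fix $\delta$ and $N$. Among sequences from $\emptyset$ to $M$ satisfying \eqref{E:chain}, minimize $\sum E(X_i)$. Among the minimizers, minimize $\sum|X_i|$. Let $2\le j\le N-1$. The first condition in \eqref{E:chain} is preserved if we replace $X_j$ by $X_{j-1}\cup X_j$. Therefore $E(X_{j-1}\cup X_j)\ge E(X_j)$, and \eqref{E:sub} gives $E(X_{j-1}\cap X_j)\le E(X_{j-1})$. The first condition is also preserved if we replace $X_{j-1}$ by $X_{j-1}\cap X_j$. The second minimization now gives $X_{j-1}\subset X_j$. For $j=1$ and $j=N$ this inclusion is trivial.

Let $\Omega^\delta_v$ be the largest $X_i$ of volume at most $v$. Its volume is at least $v-\delta$. Along a sequence $\delta\to0$, these sets converge in $L^1$ for every rational $v$, and hence for every $v$ because they are nested. Lower semicontinuity gives the energy bound.
\end{proof}

\begin{lemma}\label{L:hit}
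Suppose $h\in\mathcal S(g)$ and $\int_Mh\ge0$. Then every path from $\emptyset$ to $M$ on which $E\le W$ contains an $h$-domain of energy $W$.
\end{lemma}

\begin{proof}
The sublevel sets of a Morse function show that $W<\infty$. Every path from $\emptyset$ to $M$ contains a set of each volume $v$. For small $v$, the isoperimetric inequality bounds its energy below by $cv^{n/(n+1)}-v\sup|h|>0$. Thus $W>0=\max\{E(\emptyset),E(M)\}$.

Any path $\Phi$ from $\emptyset$ to $M$ is homotopic to $\Phi_0$ with fixed endpoints, through
\[\big(\Phi(t)\setminus\Phi_0(s)\big)\cup\big(\Phi_0(t)\cap\Phi_0(s)\big).\]
So Lemma \ref{L:interp} gives $\mathbf L\le W$. Conversely, let $w>\max\{\mathbf L,0\}$. Sampling a suitable element of $\Pi$, and adding $\emptyset$ and $M$ at the ends, gives \eqref{E:chain} for every $\delta$. Hence $W\le w$ by Lemma \ref{L:nested}. Therefore $\mathbf L=W$.

Given a path $\gamma$ as in the statement, apply Lemma \ref{L:interp} with $\eta=1/i$. We obtain an element of $\Pi$ which attains $\mathbf L$, and every $L^1$-limit of its slices as $i\to\infty$ lies on $\gamma$. Theorem \ref{T:ZZ} finishes the proof.
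\end{proof}

There could be many $h$-domains at the level $W$. The last tool shows that generically they all have the same volume.

\begin{lemma}\label{L:sard}
Let $E_\lambda(\Omega)=E(\Omega)-\lambda|\Omega|$. For almost every $\lambda\in\R$, any two $(h+\lambda)$-domains with the same value of $E_\lambda$ have the same volume.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be an $(h+\lambda_0)$-domain with boundary $\iota_0:\Sigma\to M$. For small $u\in C^{2,\alpha}(\Sigma)$ put $\iota_u=\exp_{\iota_0}(u\nu)$. The equation $H(\iota_u)=h\circ\iota_u+\lambda$ has a self-adjoint elliptic linearization, with finite dimensional kernel $K$. By the Lyapunov--Schmidt reduction, all solutions near $(0,\lambda_0)$ belong to a smooth family $u(\xi,\lambda)$ with $\xi\in K$. For $u=u(\xi,\lambda)$ define
\[e(\xi,\lambda)=\Area(\iota_u)-\int_{\Omega_0}(h+\lambda)-\int_{T_u}(h+\lambda),\]
where $T_u$ is the $(n+1)$-current swept out by $\iota_{tu}$, $0\le t\le1$. This function is smooth.

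Suppose $\iota_u$ bounds an $(h+\lambda)$-domain $\Omega$ which is $L^1$-close to $\Omega_0$. By the constancy theorem, $\Omega=\Omega_0+T_u$ as currents. Since the first variation vanishes at $\iota_u$, at this point we have
\[e=E_\lambda(\Omega),\qquad\partial_\xi e=0,\qquad\partial_\lambda e=-|\Omega|.\]

There are countably many closed manifolds $\Sigma$ up to diffeomorphism, and for each one the triples $(\Omega,\iota,\lambda)$ form a separable metric space. So countably many such families account for all domains. For two of the families set
\[f(\xi_1,\xi_2,\lambda)=e_1(\xi_1,\lambda)-e_2(\xi_2,\lambda).\]
The set $\{f=0,\ \partial_\lambda f\ne0\}$ is a smooth manifold. A pair of domains with equal energies and different volumes gives a critical point of the function $\lambda$ on this manifold. The lemma follows from Sard's theorem.
\end{proof}

\subsection{Existence of Passes}

\begin{theorem}\label{T:pass}
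Suppose $h\in\mathcal S(g)$, $\int_Mh\ge0$, and all $h$-domains of energy $W$ have the same volume. Then some $h$-domain of energy $W$ is a pass.
\end{theorem}

\begin{proof}
Lemma \ref{L:nested} gives an increasing path $\Omega_v$ with $E(\Omega_v)\le W$. By Lemma \ref{L:hit} it contains an $h$-domain $\Omega=\Omega_{v_0}$ of energy $W$. Suppose $\gamma$ is an increasing path with $\gamma(0)\subset\Omega\subset\gamma(1)$ and $E\circ\gamma<W$.

Let $D^-$ minimize $E$ among sets between $\gamma(0)$ and $\Omega$. Let $D^+$ minimize $E$ among sets between $\Omega$ and $\gamma(1)$. Both have energy less than $W$, so $|D^-|<v_0<|D^+|$. Join the following three paths:
\begin{align*}
&\Omega_v\cap D^-,&&0\le v\le v_0,&&\text{from $\emptyset$ to $D^-$};\\
&(\gamma(t)\cup D^-)\cap D^+,&&0\le t\le1,&&\text{from $D^-$ to $D^+$};\\
&\Omega_v\cup D^+,&&v_0\le v\le|M|,&&\text{from $D^+$ to $M$}.
\end{align*}

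On the first path, $\Omega_v\cup D^-$ is a competitor for $D^-$. So \eqref{E:sub} gives $E(\Omega_v\cap D^-)\le E(\Omega_v)\le W$. On the third, $\Omega_v\cap D^+$ is a competitor for $D^+$, and again $E\le W$. On the second, $\gamma(t)\cap D^-$ is a competitor for $D^-$ and $\gamma(t)\cup D^-\cup D^+$ is a competitor for $D^+$. Hence
\[E\big((\gamma(t)\cup D^-)\cap D^+\big)\le E(\gamma(t)\cup D^-)\le E(\gamma(t))<W.\]

By Lemma \ref{L:hit}, the joined path contains an $h$-domain of energy $W$, and by assumption this domain has volume $v_0$. But the first and third paths miss this volume, and the second misses this energy. This is a contradiction.
\end{proof}

We will use the pass property only through the following notion.

\begin{definition}
An {\bf outward move} of $\Omega$ is an increasing path $X_t$, $0\le t\le1$, with $X_0=\Omega$. An {\bf inward move} is a decreasing one. A move is supported in a compact set $K$ if $X_t=\Omega$ outside $K$. It has {\bf gain} $a$ and {\bf cost} $b$ if
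\[E(X_1)\le E(\Omega)-a,\qquad E(X_t)\le E(\Omega)+b\ \text{ for all }t.\]
\end{definition}

\begin{lemma}\label{L:moves}
Suppose $\Omega$ has an inward move with gain $a_1$ and cost $b_1$, and an outward move with gain $a_2$ and cost $b_2$. If the supports are disjoint, $b_2<a_1$ and $b_1<a_2$, then $\Omega$ is not a pass.
\end{lemma}

\begin{proof}
Start at the end of the inward move. Perform the outward move, and then undo the inward move. This is an increasing path from a subset of $\Omega$ to a superset of $\Omega$. Changes of energy in disjoint compact sets add. So the energy is at most $E(\Omega)-a_1+b_2$ on the first half, and at most $E(\Omega)+b_1-a_2$ on the second.
\end{proof}

\section{Regularity Estimate}\label{S:estimate}
In this section and the next we consider a sequence satisfying the following conditions.
\begin{enumerate}
\item[(A1)] The metrics $g_k$ are smooth and converge in $C^1$ to a metric $g$.
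\item[(A2)] The functions $h_k$ are smooth and uniformly bounded.
\item[(A3)] For the data $(g_k,h_k)$, the set $\Omega_k$ is an $h_k$-domain and a pass. The boundaries $\iota_k:\Sigma_k\to M$ have uniformly bounded area.
\end{enumerate}
The constants $c,C,r_0$ do not depend on $k$. Areas are counted with multiplicity.

Note that two sheets of $\Sigma_k$ which are graphs over the same connected domain are ordered over the whole domain. Indeed, they are ordered near each point, and the local order is unique because they coincide only on a null set. Since $\Sigma_k$ is a boundary, the layers between consecutive sheets lie alternately in $\Omega_k$ and in its complement.

\subsection{Tools for Regularity Estimate}
Fix a finite smooth atlas. After an affine change of coordinates, each point has a chart centered there in which
\[|(g_k)_{ab}-\delta_{ab}|\le C|x|,\qquad|\partial g_k|\le C.\]
From now on $B_r$ is a coordinate ball in such a chart. The {\bf blow-up} at scale $r_k\to0$ is obtained by dilating the chart by $1/r_k$ and multiplying the metric by $r_k^{-2}$. The rescaled metrics converge to the Euclidean metric, and the rescaled Christoffel symbols and mean curvatures are $O(r_k)$.

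Let $A(r)=\Area(\Sigma_k\cap B_r)$. The field $x^a\partial_a$ has tangential divergence $n+O(|x|)$. So the divergence theorem and the coarea formula give $(n-Cr)A\le(1+Cr)rA'$. Therefore
\begin{equation}\label{E:mono}
e^{Cr}r^{-n}\Area(\Sigma_k\cap B_r)\quad\text{is nondecreasing for }r\le r_0.
\end{equation}
In particular $\Area(\Sigma_k\cap B_r)\le Cr^n$ and $\Area(\Sigma_k)\ge c$.

For a graph $x_{n+1}=u(y)$ of bounded slope, the PMC equation has the form
\begin{equation}\label{E:graph}
a^{ij}u_{ij}=f,\qquad|f|\le C.
\end{equation}
Here $a^{ij}$ is a smooth function of $Du$ and of the metric coefficients at $(y,u)$, and it equals $\delta^{ij}$ for the Euclidean metric and $Du=0$. The term $f$ is a smooth function of $Du$ and of the values of $g_k$, $\partial g_k$ and $h_k$ at $(y,u)$.

We cannot expect pointwise curvature bounds, so we measure regularity by the turning of the tangent plane. Embed $M$ smoothly in some $\R^L$, and let $T(x)\subset\R^L$ be the tangent plane of $\Sigma_k$ at $x$. Let $\rho_k(x)$ be the largest $r\le r_0$ such that $|T-T(x)|\le\eps_0$ on the intrinsic ball of radius $r$ about $x$. For each $k$ we have $\inf\rho_k>0$.

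\begin{lemma}\label{L:graph}
If $\eps_0$ and $r_0$ are small, the following holds for $r\le\rho_k(x)$. In a rotated chart at $\iota_k(x)$, the sheet through $x$ is a graph of slope at most $C\eps_0$ over the disk $D_{r/2}$, and
\[r^{q-n}\int_{D_{r/4}}|D^2u|^q\le C_q\qquad\text{for every }q<\infty.\]
\end{lemma}

\begin{proof}
The graph property follows from the definition of $\rho_k$. In \eqref{E:graph} we then have $|a^{ij}-\delta^{ij}|\le C(\eps_0+r_0)$. If this is small, the Calder\'on--Zygmund estimate for the Laplacian gives an interior $W^{2,2n}$ bound. So $Du$ and $a^{ij}$ have a scale invariant H\"older bound. Now \cite[Theorem 9.11]{GT} applies for every $q$.
\end{proof}

Thus wherever $\rho_k$ is bounded below, before or after rescaling, a subsequence of the graphs converges in $C^1$ and weakly in $W^{2,q}$. The usual patching of graphs, as in \cite{L,Br}, produces a limit immersion $F$ of a manifold $S$. Convergence means that every compact $K\subset S$ admits $C^1$ embeddings $e_k:K\to\Sigma_k$ with $\iota_k\circ e_k\to F$ in $C^1$. The outer normals converge to a unit normal of $F$. Limits of blow-ups are smooth minimal immersions in $\R^{n+1}$.

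\begin{lemma}\label{L:blowup}
Suppose $r_k=\rho_k(x_k)\to0$, and $\rho_k\ge r_k/2$ on the intrinsic ball of radius $R_kr_k$ about $x_k$, where $R_k\to\infty$. Then a subsequence of the blow-ups at scale $r_k$, based at $x_k$, converges to a complete connected minimal immersion through the origin. This limit is not flat, and it is unstable.
\end{lemma}

\begin{proof}
By Lemma \ref{L:graph} there is a complete two-sided limit with bounded curvature. It is not flat, because $|T-T(x_k)|=\eps_0$ at some point within intrinsic distance $r_k$ of $x_k$. By \eqref{E:mono} its area in $B_R$ is at most $CR^n$, and in particular it is proper. For $n\le6$, a stable two-sided properly immersed minimal hypersurface of $\R^{n+1}$ with this area growth is flat. This is due to Schoen--Simon--Yau \cite{SSY} for $n\le5$ and to Bellettini \cite{B} for $n=6$. So the limit is unstable.
\end{proof}

Instability of the limit does not make $\Sigma_k$ unstable in the sense of \eqref{E:second}. It does give moves whose cost is much smaller than their gain.

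\begin{lemma}\label{L:unstable}
Suppose blow-ups at scale $r_k$ converge to a minimal immersion $F:S\to\R^{n+1}$, and $\varphi\in C_c^\infty(S)$ has negative second variation of area. Let $U$ be a bounded neighborhood of $F(\spt\varphi)$. Then there is $a>0$ such that, for large $k$, $\Omega_k$ has both an inward and an outward move with gain $ar_k^n$ and cost $o(r_k^n)$. In the rescaled chart these moves are supported in $U$.
\end{lemma}

\begin{proof}
Smoothing $|\varphi|$, we may assume $\varphi\ge0$. Let $N$ be the limit of the outer normals, and let $K$ be a compact domain containing $\spt\varphi$ in its interior. For small $s_0$, the area of $F+s\varphi N$ on $K$ is at most that of $F$ when $|s|\le s_0$, and it is strictly smaller when $s=\pm s_0$.

Let $F_k=\iota_k\circ e_k$ in the rescaled chart, and put $\Psi_k(x,s)=F_k(x)+s\varphi(x)N(x)$. Its Jacobian is
\[\varphi\det(\partial_1F_k+s\varphi\,\partial_1N,\dots,\partial_nF_k+s\varphi\,\partial_nN,N).\]
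For small $s_0$ and large $k$ this does not change sign. For $s\ge0$, let $m_s$ be the multiplicity function of $\Psi_k$ on $K\times[0,s]$. Then $w_s=1_{\Omega_k}+m_s$ is an integer valued $BV$ function. As a current, its boundary is $\Sigma_k$ with the piece $F_k$ replaced by $F_k+s\varphi N$. The sets
\[X_s=\{w_s\ge1\}=\Omega_k\cup\Psi_k(K\times[0,s])\]
form an increasing path. In the rescaled metric, the coarea formula gives
\[P(X_s)\le\int|Dw_s|\le P(\Omega_k)+\Area(F_k+s\varphi N)-\Area(F_k).\]
The last difference converges, uniformly in $s$, to the corresponding Euclidean difference for $F$. In the original scale, the integral of $h_k$ changes by $O(r_k^{n+1})$. This gives the outward move. For the inward move take $s\le0$ and subtract the multiplicity function instead.
\end{proof}

\subsection{Estimate Away from One Point}

\begin{theorem}\label{T:estimate}
There are $c>0$ and points $p_k\in M$ such that
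\[\rho_k(x)\ge c\,\dist(\iota_k(x),p_k)\qquad\text{for all $k$ and all }x\in\Sigma_k.\]
\end{theorem}

\begin{proof}
Choose $x_k$ with $t_k:=\rho_k(x_k)\le2\inf\rho_k$, and let $p_k=\iota_k(x_k)$. Suppose the estimate fails. Along a subsequence there are points $z_k$ and numbers $R_k\to\infty$ with
\[R_k\rho_k(z_k)/\dist(\iota_k(z_k),p_k)\to0.\]
If some point within intrinsic distance $R_k\rho_k(z_k)$ of $z_k$ has $\rho_k<\rho_k(z_k)/2$, move $z_k$ to that point and repeat. The process stops because $\inf\rho_k>0$. The total displacement is at most $2R_k$ times the initial value of $\rho_k(z_k)$. So we may assume that Lemma \ref{L:blowup} applies at $z_k$ with $r_k=\rho_k(z_k)$, and that
\[\dist(\iota_k(z_k),p_k)/r_k\to\infty.\]
By Lemmas \ref{L:blowup} and \ref{L:unstable}, $\Omega_k$ has an inward and an outward move, supported within distance $O(r_k)$ of $\iota_k(z_k)$, with
\begin{equation}\label{E:first}
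\text{gain }ar_k^n,\qquad\text{cost }o(r_k^n).
\end{equation}
We will find another move supported within distance $O(r_k)$ of $p_k$. The two supports are then disjoint for large $k$. Since $t_k\le2r_k$, after passing to a subsequence there are two cases.

\emph{Case 1: $t_k/r_k$ has a positive limit.} Since $\rho_k\ge t_k/2$ everywhere, Lemmas \ref{L:blowup} and \ref{L:unstable} also apply at $x_k$. They give an outward move near $p_k$ with gain $a'r_k^n$ and cost $o(r_k^n)$, where $a'>0$. Together with the inward move \eqref{E:first}, this contradicts Lemma \ref{L:moves}.

\emph{Case 2: $t_k/r_k\to0$.} Work in the chart at $p_k$. Put $s_k=\sigma r_k$, where the constant $\sigma>0$ is chosen below. We claim that
\begin{equation}\label{E:almost}
E(D)\ge E(\Omega_k)-o(s_k^n)\qquad\text{for all $D$ with $D=\Omega_k$ outside }\overline{B_{s_k}},
\end{equation}
uniformly in $D$.

Otherwise, along a subsequence, some such $D$ has $E(D)\le E(\Omega_k)-2\eta s_k^n$ with a fixed $\eta>0$. By \eqref{E:sub}, one of $D\cap\Omega_k$ and $D\cup\Omega_k$ has energy at most $E(\Omega_k)-\eta s_k^n$. Call it $D'$. By \eqref{E:mono},
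\[P(D';\overline{B_{s_k}})\le P(\Omega_k;\overline{B_{s_k}})+Cs_k^{n+1}\le Cs_k^n.\]
The sets $(D'\cap B_t)\cup(\Omega_k\setminus B_t)$, $0\le t\le s_k$, form an inward or an outward move. Their perimeter is at most $P(\Omega_k)+P(D';\overline{B_{s_k}})+\HH^n(\partial B_t)$. So the move has gain $\eta s_k^n$ and cost $C_1s_k^n$, where $C_1$ does not depend on $\sigma$ or $\eta$. We choose $\sigma$ so that $C_1\sigma^n<a$. Pairing this move with the move \eqref{E:first} of the opposite direction contradicts Lemma \ref{L:moves}. This proves \eqref{E:almost}.

Now blow up at scale $s_k$. By \eqref{E:almost}, a subsequence of the rescaled sets converges to a perimeter minimizer in $B_1$, and the perimeter measures converge. This is the cut and paste argument of \cite[Theorem 21.14]{M}, which is unaffected by errors tending to zero. Since $n\le6$, the minimizer has smooth boundary, so its density at the origin is at most $1$. Since $t_k/s_k\to0$, \eqref{E:mono} gives
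\[\limsup_{k\to\infty}\frac{\Area(\Sigma_k\cap B_{Rt_k})}{\omega_n(Rt_k)^n}\le1\qquad\text{for every }R>0,\]
where $\omega_n$ is the volume of the unit $n$-ball. Hence the limit given by Lemma \ref{L:blowup} at $x_k$ passes through the origin and has area ratios at most $1$. By the Euclidean monotonicity formula it is a hyperplane. This contradicts Lemma \ref{L:blowup}.
\end{proof}

The last paragraph uses White's blow-up argument \cite{W} in place of Allard's theorem.

\section{Compactness Theorem}\label{S:compact}
The goal of this section is the following theorem.

\begin{theorem}\label{T:compact}
Assume (A1)--(A3), and suppose $h_k\to h$ uniformly. Then there are a point $p\in M$ and a nonempty closed two-sided almost embedded hypersurface $\Sigma$ satisfying (1) and (2) of Theorem \ref{T:main}, such that a subsequence of $\Sigma_k$ converges to $\Sigma$ sheet by sheet in $C^1_{\rm loc}(M\setminus\{p\})$. The areas and the associated currents converge on all of $M$.
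\end{theorem}

\subsection{Limit Away from One Point}
Pass to a subsequence with $p_k\to p$. By Theorem \ref{T:estimate}, Lemma \ref{L:graph} and the area bound, the part of $\Sigma_k$ in any compact subset of $M\setminus\{p\}$ is covered by a bounded number of graphs of uniform size. A subsequence therefore converges to a proper two-sided immersion $\Sigma'\to M\setminus\{p\}$. By \eqref{E:mono} no area is lost at $p$, so $\Sigma'$ is nonempty. The limit inherits \eqref{E:mono}. It also inherits the estimates of Lemma \ref{L:graph} at the scale $c\dist(\cdot,p)$.

In \eqref{E:graph}, the functions $a^{ij}$ and $f$ converge uniformly and $D^2u$ converges weakly. Hence $H=h$ almost everywhere on $\Sigma'$. A transverse intersection of two limit sheets would force one for $\Sigma_k$. So the sheets through a point are tangent, and near that point they are limits of ordered graphs. Thus $\Sigma'$ is almost embedded.

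We will blow up the limit at a fixed point. By a diagonal argument, any limit obtained in this way is also a limit of blow-ups of a subsequence of $\Sigma_k$, away from the origin. So Lemmas \ref{L:unstable} and \ref{L:moves} remain available.

\subsection{Removable Singularity}
Suppose $p$ lies in the closure of $\Sigma'$, and use a chart centered at $p$ with $g_{ab}(0)=\delta_{ab}$.

\begin{lemma}\label{L:ends}
Near $p$, the immersion $\Sigma'$ consists of finitely many ends. For any sequence of scales tending to zero, there are a subsequence and a hyperplane such that the blow-ups of each end converge to one copy of that hyperplane in $C^1_{\rm loc}(\R^{n+1}\setminus\{0\})$.
\end{lemma}

\begin{proof}
A subsequence of the blow-ups of $\Sigma'$ converges to a proper two-sided minimal immersion into $\R^{n+1}\setminus\{0\}$. By \eqref{E:mono} its area ratios are constant. So it is the cone over a closed minimal immersion into $S^n$.

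Suppose the cone is not flat. Since $n\le6$, it is unstable by the theorem of Simons \cite{Si}. Take a test function with negative second variation, and a dilate of it supported in a disjoint annulus. Lemma \ref{L:unstable} gives an inward and an outward move which contradict Lemma \ref{L:moves}.

Thus each component of the cone covers a punctured hyperplane. There are no transverse intersections, so all components cover the same hyperplane. Over any annulus in it, the approximating parts of $\Sigma_k$ form a finite covering with ordered sheets. Such a covering is trivial. Hence the cone consists of single copies of the punctured hyperplane, also when $n=2$.

It follows that for all small $s$, the part of $\Sigma'$ in $B_s\setminus B_{s/4}$ consists of finitely many graphs, each close to a flat annulus after rescaling. Following these graphs inward gives the ends.
\end{proof}

\begin{theorem}\label{T:remove}
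For each end $\Gamma$, the set $\Gamma\cup\{p\}$ is near $p$ a graph of class $W^{2,q}$ for every $q<\infty$.
\end{theorem}

\begin{proof}
Since $g$ is only $C^1$, we prove the improvement of flatness directly. Define
\[\beta(s)=\min_\pi\ \sup_{\Gamma\cap B_s}\frac{\dist(\cdot,\pi)}{s},\]
where $\pi$ runs over hyperplanes through $0$. By Lemma \ref{L:ends}, $\beta(s)\to0$ as $s\to0$. Fix $C_0\ge1$ such that every harmonic function $v$ on $D_1$ with $|v|\le1$ satisfies
\[|v(y)-v(0)-Dv(0)\cdot y|\le C_0|y|^2\qquad\text{on }D_{1/2}.\]
Let $\theta=1/(8C_0)$. We claim that there is $C$ such that for small $s$,
\begin{equation}\label{E:decay}
\beta(\theta s)\le\tfrac12\beta(s)+Cs.
\end{equation}

Otherwise there are $s_j\to0$ with $\beta(\theta s_j)>\frac12\beta_j+js_j$, where $\beta_j=\beta(s_j)$. Since $\beta(\theta s)\le\beta(s)/\theta$, we have $s_j=o(\beta_j)$. Let $\Gamma_j$ be the blow-up at scale $s_j$, rotated so that the optimal hyperplane is $\{x_{n+1}=0\}$. Over compact subsets of $D_1\setminus\{0\}$ it is the graph of a function $u_j$ with $|u_j|\le\beta_j$ and $Du_j\to0$. This function solves \eqref{E:graph} with coefficients tending to the identity and right side $O(s_j)$. So a subsequence of $u_j/\beta_j$ converges locally in $C^1$ to a harmonic function $v$ on $D_1\setminus\{0\}$ with $|v|\le1$. It extends harmonically across $0$. The affine function
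\[\ell_j=x_{n+1}-\beta_j\big(v(0)+Dv(0)\cdot y\big)\]
therefore satisfies
\begin{equation}\label{E:affine}
|\ell_j|\le(C_0\theta^2+o(1))\beta_j
\end{equation}
on $\Gamma_j\cap\partial B_\theta$.

On $\Gamma_j\cap B_1$ the coordinate functions have Laplacian $O(s_j)$, and $\Delta|x|^2\ge n$. Hence $\psi=\pm\ell_j+Cs_j|x|^2$ is weakly subharmonic for a suitable $C$. The maximum principle holds for $\psi$ in spite of the puncture. To see this, let $m$ be its maximum on $\Gamma_j\cap\partial B_\theta$, and test with $(\psi-m)_+$ cut off in $B_\tau$. Since $\psi$ is Lipschitz, \eqref{E:mono} shows that the cutoff error is $O(\tau^{n-1})$. Letting $\tau\to0$ gives $(\psi-m)_+=0$ on $\Gamma_j\cap B_\theta$.

So \eqref{E:affine} holds on all of $\Gamma_j\cap B_\theta$, and by continuity at $0$. Using the hyperplane $\{\ell_j=\ell_j(0)\}$ we get
\[\beta(\theta s_j)\le(2C_0\theta+o(1))\beta_j=(\tfrac14+o(1))\beta_j.\]
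This contradiction proves \eqref{E:decay}.

Iterating \eqref{E:decay} gives $\beta(s)\le Cs^\mu$ for some $\mu\in(0,1)$. The optimal hyperplanes at scales $s$ and $\theta s$ differ by $O(s^\mu)$, so they converge. By Lemma \ref{L:ends}, $\Gamma$ is then a graph over a punctured disk in the limit hyperplane, with $|u|\le C|y|^{1+\mu}$ and $Du\to0$ at the puncture. Interior estimates on dyadic annuli give
\[\int_{D_s\setminus D_{s/2}}|D^2u|^q\le C_qs^{\,n-(1-\mu)q}.\]
Thus $u$ extends across $0$ as a function in $C^1\cap W^{2,q}$ for some $q>n$. It solves \eqref{E:graph} almost everywhere, with continuous coefficients and bounded right side. By \cite[Lemma 9.16]{GT} it lies in $W^{2,q}_{\rm loc}$ for every $q<\infty$.
\end{proof}

Adding one point to each end gives a closed two-sided immersion $\iota:\Sigma\to M$. The sheets through $p$ are tangent by Lemma \ref{L:ends}. They are ordered over every annulus, hence over a disk. So $\Sigma$ is almost embedded.

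\subsection{Number of Sheets}

\begin{theorem}\label{T:two}
At most two sheets of $\Sigma$ pass through any point. If there are two, their normals at that point are opposite.
\end{theorem}

\begin{proof}
Suppose $m$ sheets pass through a point, and blow up at that point. They converge in $C^1$ to a hyperplane. Fix a cylinder over a unit disk in this hyperplane whose closure misses the origin. By the diagonal argument there are scales $r_k\to0$ such that, along a subsequence, the blow-up of $\Sigma_k$ in this cylinder consists of graphs $u_1\le\dots\le u_m$ tending to $0$ in $C^1$. The layers between them lie alternately in $\Omega_k$ and in its complement. In particular, consecutive sheets have opposite normals in the limit.

If $m\ge3$, there is a thin layer of each kind. Remove from $\Omega_k$ the part of the first layer which lies over a disk of radius $t$, for $0\le t\le1/4$. This deletes two faces and adds a wall of height $o(1)$. So the rescaled perimeter changes by at most $-2\omega_nt^n+o(1)$. We get an inward move with gain $cr_k^n$ and cost $o(r_k^n)$. Filling in the layer of the other kind over a disjoint disk gives an outward move with the same bounds. This contradicts Lemma \ref{L:moves}.
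\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compact}]
Only the last assertion of Theorem \ref{T:main}(1) remains. The sheets are $C^{1,\alpha}$ for every $\alpha<1$. If $g\in C^{1,\alpha}$ and $h\in C^{0,\alpha}$, then $a^{ij}$ and $f$ in \eqref{E:graph} are $C^{0,\alpha}$. Schauder theory gives $u\in C^{2,\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:minimal}]
Replacing $(h,\Omega,\nu)$ by $(-h,M\setminus\Omega,-\nu)$ changes the energy by a constant and preserves the statement. So we may assume $\int_Mh\ge0$. Choose smooth metrics $g_k\to g$ in $C^1$. Choose $h_k\in\mathcal S(g_k)$ converging uniformly to $h$, with positive integral with respect to $g_k$. Since $\mathcal S(g_k)$ is open, Lemma \ref{L:sard} allows us to add a small positive constant to $h_k$ so that the hypotheses of Theorem \ref{T:pass} hold. Let $\Omega_k$ be the pass given by that theorem. Its energy is the width $W_k$ of $(g_k,h_k)$.

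A bound on any of the energies gives a bound on the perimeter, and on sets of bounded perimeter the energies of $(g_k,h_k)$ converge uniformly to $E$. Hence $W_k\to W$, and the areas of $\partial\Omega_k$ are bounded. So (A1)--(A3) hold, and Theorem \ref{T:compact} gives $\Sigma$ with properties (1) and (2). After passing to a subsequence, $\Omega_k\to\Omega$ in $L^1$. Then $\partial\Omega=\iota_\#\Sigma$ and
\[\Area(\Sigma)-\int_\Omega h=\lim W_k=W.\]

Finally, on the set where two sheets coincide, their first and second derivatives agree almost everywhere. Their normals are opposite, so $h=-h$ almost everywhere on this set. This proves (3). Theorem \ref{T:minimal} is the case $h=0$.
\end{proof}

\section{Examples}\label{S:examples}
We end by showing that the pass property in Theorem \ref{T:compact} cannot be replaced by stability.

\begin{example}\label{X:pin}
{\bf Making a hypersurface stable.} Let $g$ and $h$ be smooth, and let $\Sigma$ be a closed embedded two-sided hypersurface with $H=h$. Let $d$ be the signed distance to $\Sigma$, increasing in the direction of $\nu$. Take $\psi\in C_c^\infty(\R)$ with $|\psi|\le1$, $\psi(0)=0$ and $\psi'(0)=1$. For large $K$, define $h'=h-\eps\psi(Kd)$ near $\Sigma$ and $h'=h$ elsewhere. Then $|h'-h|\le\eps$, and along $\Sigma$ we have
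\[h'=h,\qquad\partial_\nu h'=\partial_\nu h-\eps K.\]
So $\Sigma$ has prescribed mean curvature $h'$, and the form \eqref{E:second} for $h'$ is positive definite when $K$ is large. The same construction works on compact parts of a properly embedded hypersurface.
\end{example}

\begin{example}
{\bf Losing the equation.} There are embedded surfaces in $\R^3$ with a fixed nonzero constant mean curvature $H_0$ which converge as varifolds to a plane of multiplicity two. They are due to Gro{\ss}e-Brauckmann \cite{GB}; see the discussion in \cite[Section 1.2]{BW}. By Example \ref{X:pin}, in any fixed ball they are strictly stable for smooth functions $h_k\to H_0$ converging uniformly. Their limit does not have mean curvature $H_0$.
\end{example}

\begin{remark}
The restriction $n+1\le7$ enters through Theorem \ref{T:ZZ}, the smoothness used in Lemma \ref{L:sard}, the theorems on stable hypersurfaces and cones, and the regularity of minimizers. We do not know whether Theorem \ref{T:main} holds in higher dimensions with a singular set of dimension at most $n-7$.
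\end{remark}

\end{document}
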